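# Purity and temperedness of Satake parameters for exceptional groups over totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the generalized Ramanujan conjecture at unramified places for generic cusp forms on $F_4$, ${}^2E_6$ and $E_8$ over totally real fields, and on $E_7$ over totally real fields of even degree. We assume regular discrete series at infinity and one supercuspidal component in a stable packet, and we exclude primes ramified in the field. The proof counts points on projective varieties in characteristic $p$ that replace the missing Shimura varieties.

## 1. Introduction

Throughout, $F$ is a totally real field with adeles $\mathbb A$, and $G$ is an absolutely almost simple, simply connected $F$-group. Satake parameters are written $s(\pi_v)$. An *even Weil $q$-number* is an algebraic number whose complex conjugates all have the same absolute value $q^j$, with $j\in\mathbb Z$.

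The generalized Ramanujan conjecture predicts that globally generic cuspidal representations are tempered. Arthur's conjectures, in Clozel's formulation [Cl2], also predict that Satake parameters of cohomological representations have Weil numbers as eigenvalues.

### Previous results

Over number fields, temperedness is known for holomorphic modular and Hilbert modular forms (Deligne, Blasius). It is known for regular algebraic polarizable representations of $GL_n$ (Clozel, Harris–Taylor, Shin, Caraiani; see [Cl3]), and for $GL_2$ over CM fields in parallel weight (Allen et al., Boxer–Calegari–Gee–Newton–Thorne). Transfer to $GL_n$ yields cases for classical groups (Cogdell–Kim–Piatetski-Shapiro–Shahidi, Arthur) and for $G_2$ (through the theta lift of Ginzburg–Rallis–Soudry).

All these results rest on Shimura varieties, and $F_4$ and $E_8$ have none. To my knowledge, for $F_4,E_6,E_7,E_8$ over number fields only bounds were known, apart from lifts from smaller groups.

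Over function fields there are results for general groups by Sawin–Templier [ST] and Ciubotaru–Harris [CH], an announcement by Gaitsgory–Lafforgue–Raskin [Ra], and the recent preprints [OAI]. Their methods use the geometry of the curve.

### Results

Let $\pi$ be a cuspidal automorphic representation of $G(\mathbb A)$. Consider three hypotheses.

* **(G)** $G$ has an inner twist $G^c$ that is trivial at all finite places and is *definite*, meaning that $G^c(F\otimes\mathbb R)$ is compact.
* **(∞)** $\pi_\infty$ is a discrete series with the infinitesimal character of an irreducible algebraic representation $\xi$. The highest weight of $\xi$ is regular at each place where $G$ is noncompact.
* **(S)** For some finite place $u$, the component $\pi_u$ belongs to a finite list of irreducible supercuspidal representations $\text{c-Ind}_{K_j}^{G(F_u)}\rho_j$, with $K_j$ compact open, whose characters have stable sum. Repetitions are allowed.

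For definite $G$, (G) and (∞) are automatic. The obstruction to (G) lies in $\pi_1(G_{\rm ad})_{\mathrm{Gal}(\bar F/F)}$ [K1, 2.6]. Hence (∞) implies (G) in types $G_2,F_4,E_6,E_8$; for $E_6$, complex conjugation acts by $-1$ on $\mathbb Z/3$. Split $E_7$ satisfies (G) when $[F:\mathbb Q]$ is even. In large residue characteristic, (S) holds for every member of a supercuspidal $L$-packet [DR, FKS].

**Theorem A.** *Assume (G), (∞) and (S). Let $v$ be a finite place at which $G$ and $\pi$ are unramified, and whose residue characteristic $p$ is unramified in $F$.*

1. *Every eigenvalue of $\mathrm{Ad}\,s(\pi_v)$ is an even Weil $q_v$-number.*
2. *If $\pi_v$ is generic, then it is tempered.*

**Corollary B.** *Let $G/\mathbb Q$ be split of type $F_4$ or $E_8$, or quasi-split of type ${}^2E_6$. A globally generic cuspidal representation satisfying (∞) and (S) is tempered at every prime where it is unramified.*

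I claim novelty for types $F_4,E_6,E_7,E_8$. Nothing is proved at ramified places or without (S).

### Method

The starting point is the "Flex" construction of Bültel [Bü2], as developed by Hedayatzadeh and Partofard [HP]. In a graded Frobenius module, a non-minuscule modification of lattices is cut into minuscule steps by lattices $\Lambda'+p^j\Lambda$. The steps are then placed in unused grades, which produces a Dieudonné module. We use only this idea, in characteristic $p$, and none of the theorems of [HP] or [Bü2].

We place the same modification in many disjoint blocks of grades. The resulting abelian schemes are isogenous and can be tensored with one another. Tensor products of abelian varieties were used to impose exceptional structures in [Bü1, Bü2]. Here they give a rational tensor calculus in bounded degree (§4), and then a moduli space for any definite $G$ (§5).

Kottwitz's counting method and Deligne's purity theorem then prove Theorem A(1) when $[F_v:\mathbb Q_p]$ is large (§§6–7). Cyclic base change creates the unused grades (§8). Base change also plays a role in [ST], and the idea of combining weights with unitarity comes from [CH].

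## 2. Stable sums

Let $\mathfrak c=\operatorname{Spec}F[G]^G$. The *class* of an element of $G$ is its image in $\mathfrak c$. Centralizers of semisimple elements are connected. We have $H^1(F_x,G)=1$ for finite $x$, and $G$ satisfies the Hasse principle.

On a centralizer or twisted centralizer $I$ over $F_x$, use the Haar measure defined by the Killing form of $G$, multiplied by $L_x(1,X^*(I))$ if $x$ is finite. These measures are compatible with inner twisting. Suppose a global $I$ has anisotropic centre and is, at each finite place, an inner form of the centralizer attached to $c\in\mathfrak c(F)$. Then the product measure is $\kappa(c)$ times Tamagawa measure, where $\kappa(c)$ depends only on $c$.

For $c\in\mathfrak c(F_x)$ put
$$SO_c(f_x)=\sum_\gamma e(G_\gamma)\,O_\gamma(f_x).$$
The sum runs over semisimple $G(F_x)$-conjugacy classes of class $c$, and $e$ is the Kottwitz sign. For a cyclic extension, define $SO_c(\phi_x)$ in the same way from twisted orbital integrals at elements whose norm is semisimple of class $c$.

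For unramified groups and extensions and spherical $\phi$, the base change fundamental lemma states
$$SO_c(\phi)=SO_c(b\phi)\quad\text{for all }c,\tag{2.1}$$
where $b$ is the base change homomorphism. See [Cl1, La1], and [Ha] for the statement at all semisimple elements.

With the data of (S), put
$$f_u=\sum_j \operatorname{vol}(K_j)^{-1}\operatorname{tr}\rho_j^\vee,$$
each term being extended by zero. For irreducible $\pi'$, the trace $\operatorname{tr}\pi'(f_u)$ is the number of times $\pi'$ occurs in the list.

**Lemma 2.1.** *For semisimple $\gamma\in G(F_u)$, the number $e(G_\gamma)O_\gamma(f_u)$ depends only on the class of $\gamma$. It vanishes unless $G_\gamma$ has anisotropic centre.*

*Proof.* Suppose first that $\gamma$ is regular. The orbital integral vanishes if $\gamma$ is not elliptic. Otherwise it is $\operatorname{vol}(G_\gamma(F_u))^{-1}$ times the complex conjugate of the stable character in (S).

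In general, choose a maximal torus $T$ elliptic in $I=G_\gamma$. For regular $t\in T$ near $1$, the degree zero term in the germ expansion of $O_{\gamma t}(f_u)$ is a nonzero multiple of $O_\gamma(f_u)$ [Ro]. This gives the vanishing.

If $I$ has anisotropic centre, the multiple is
$$(-1)^{\operatorname{rk}_{F_u}I}\big/\big(d(\mathrm{St}_I)\operatorname{vol}T(F_u)\big).$$
The torus $T$ transfers to all inner forms of $I$, and the formal degree $d(\mathrm{St}_I)$ is invariant under inner twisting [K2]. So the assertion follows from the regular case. ∎

The next lemma is a form of Kottwitz's argument in [K2]. Write $\tau(I)$ for the Tamagawa number.

**Lemma 2.2.** *Let $J$ be a connected reductive $F$-group satisfying the Hasse principle, with $H^1(F_x,J)=1$ for finite $x$. Let $Z$ be a homogeneous space of $J$ with connected reductive stabilizers $I_z$. Let $\omega_x$ be functions on the finite sets $J(F_x)\backslash Z(F_x)$ such that:*

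* *$\omega_u$ is constant, and is zero unless the stabilizers have anisotropic centre over $F_u$;*
* *almost every $\omega_x$ is supported on one orbit, the product of these values converges absolutely, and each $z\in Z(F)$ lies in that orbit for almost all $x$.*

*Then*
$$\sum_{z\in J(F)\backslash Z(F)}\tau(I_z)\prod_x\omega_x(z)=\prod_x\ \sum_{o\in J(F_x)\backslash Z(F_x)}\omega_x(o).$$

*Proof.* We may assume that $\omega_u\ne0$ and that every $Z(F_x)$ is nonempty.

The gerbe $[Z/J]$ is then everywhere locally neutral. The toric quotient of its band is anisotropic at $u$, so it has no nonzero locally trivial class in $H^2$. By Borovoi's Hasse principle [Bo, §6], the gerbe is neutral. For connected $I$, the map $H^1(F,I)\to\prod_{x\mid\infty}H^1(F_x,I)$ is surjective. We can therefore choose an object of the gerbe whose $J$-torsor is trivial at infinity, and hence trivial. Thus $Z(F)\neq\emptyset$.

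Fix a rational point with stabilizer $I$. Global and local orbits correspond to the kernels of $H^1(I)\to H^1(J)$. A global class lies in the kernel exactly when all its localizations do.

Let $C$ be the dual of the finite group $Z(\hat I)^{\mathrm{Gal}(\bar F/F)}$. The image of $H^1(F,I)$ in $\bigoplus_xH^1(F_x,I)$ is the kernel of a sum map to $C$ [K1, 2.6]. Each nonempty fibre has total Tamagawa mass $|C|$, because $\tau(I)=|C|/|\ker^1(F,I)|$ and these numbers are invariant under inner twisting [K2].

Since the centre is anisotropic at $u$, the map $H^1(F_u,I)\to C$ is a surjective homomorphism. So each family of classes away from $u$ has exactly $|H^1(F_u,I)|/|C|$ completions at $u$ that come from global classes. The formula follows. ∎

For $f=\bigotimes f_x$ with the above $f_u$, put
$$T(f)=\sum_{c\in\mathfrak c(F)}\kappa(c)\prod_xSO_c(f_x).$$
Only classes elliptic at $u$ contribute. If $G$ is definite, apply Lemma 2.2 to each semisimple class in the trace formula for a compact quotient. The product formula for Kottwitz signs gives
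$$\operatorname{tr}\big(f\mid L^2(G(F)\backslash G(\mathbb A))\big)=T(f).\tag{2.2}$$

## 3. Tensors and lattices

In §§3–7, $G$ is definite. Let $\mathcal K$ be the reductive model over $\mathcal O=\mathcal O_{F_v}$ for which $\pi_v$ is spherical.

Choose an $F$-representation $V$, of dimension $N$, and a lattice $V_0\subset V\otimes F_v$ such that $\mathcal K\to GL(V_0)$ is a closed immersion. A large subrepresentation of $F[G]$ will do. By averaging and weak approximation, $V$ has a totally positive invariant quadratic form.

The group $G\subset SL(V)$ is reductive, and $V^*\cong\bigwedge^{N-1}V$ for $SL(V)$. So $G$ is the stabilizer in $GL(V)$ of a tuple $t_0\in\bigoplus_iV^{\otimes m_i}$.

Let $E$ be an imaginary quadratic field in which $p=\mathfrak p\bar{\mathfrak p}$ splits, and put $L=FE$. The quadratic form extends to a hermitian form $h_0$ on $V_L$.

Let $R$ be an $F$-algebra and $(H,h)$ a nondegenerate hermitian $L\otimes_FR$-module of rank $N$. A tuple $t\in\bigoplus H^{\otimes m_i}$ is a *$G$-structure* if $(H,h,t)$ is étale locally isomorphic to $(V_L,h_0,t_0)$.

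Regard $t_i$ as a map $H^{\otimes0}\to H^{\otimes m_i}$, with adjoint $t_i^\dagger$. A *diagram* is an $F$-linear combination of composites of permutations and maps $t_i\otimes1$, $t_i^\dagger\otimes1$ between tensor powers of $H$.

**Lemma 3.1.** *There are finitely many diagrams whose vanishing is equivalent to $t$ being a $G$-structure. For an automorphism $\gamma$ of a $G$-structure, the coordinates of its class are polynomials in the traces $\operatorname{tr}\gamma^j$ and in scalar diagrams in which $\gamma\otimes1$ is also allowed. The same formulas work after any totally real extension of $F$.*

*Proof.* Let $O$ be the $GL(V)$-orbit of $(t_0,t_0^\dagger)$ in $\bigoplus(V^{\otimes m_i}\oplus V^{*\otimes m_i})$. Over $L$ it is the base change of the orbit $U(V_L)t_0\cong U(V_L)/G$. It is closed, since $U(V_L)$ is compact at a real place [Bi].

Its ideal is generated by a finite-dimensional $GL(V)$-module. So $O$ is the zero scheme of finitely many equivariant polynomial maps to spaces $\operatorname{Hom}(V^{\otimes a},V^{\otimes b})$. By the first fundamental theorem of invariant theory, these maps are diagrams.

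Likewise, $GL(V)\times^GG$ is closed in $O\times\operatorname{End}(V)$. Class functions on $G$ therefore extend to $GL(V)$-invariant polynomials, and the first fundamental theorem applies again. ∎

Let $M_0\geq\max m_i$ bound the tensor powers occurring in these formulas. For each symmetric subset $\Delta$ of $\{\chi\in\mathbb Z^N:\|\chi\|_1\le2M_0\}$, the monoid of relations
$$\sum_{\chi\in\Delta} n_\chi\chi=0,\qquad n_\chi\in\mathbb Z_{\ge0},$$
is finitely generated. Fix $M\ge2M_0$ such that $M\ge M_0\sum n_\chi$ for all generators and all $\Delta$.

Suppose now that $G$ splits at $v$. Let $\mathcal I$ be an Iwahori group scheme in $\mathcal K$. Let $\mathcal P$ be the parahoric generated by $\mathcal I$ and the affine simple reflection not in $\mathcal K$. The quotients $\mathcal K/\mathcal I$ and $\mathcal P/\mathcal I$ are the flag variety and $\mathbb P^1$. Let $d$ be the sum of their dimensions.

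Choose a $\mathcal P$-stable lattice $V'$ and an even $e>0$ with $p^{e/2}V_0\subset V'\subset V_0$. The Flex lattices
$$V_i=V'+p^{\lfloor i/2\rfloor}V_0\qquad(0\le i\le e)$$
are $\mathcal I$-stable, and $V_e=V'$. Until §8 we assume that there are enough grades:

**(R)** $G$ splits at $v$, and $r=[F_v:\mathbb Q_p]$ is even and at least $2e(M+2)$.

Put $q=p^r$ and $k=\bar{\mathbb F}_p$. Let $\sigma$ be the $q$-Frobenius on Witt vectors.

## 4. Tensor powers of abelian schemes

Let $w$ be the place of $L$ above $v$ and $\mathfrak p$. Number the embeddings $\iota_i:L\to W(k)[1/p]$ inducing $w$ by $i\in\mathbb Z/r$, so that Frobenius raises $i$ by one.

For a large finite field $k_0=\mathbb F_{q^{n_0}}$, fix an abelian scheme $B/W(k_0)$ with complex multiplication by $\mathcal O_L$ and a prime-to-$p$ polarization. Choose its CM type so that, among embeddings inducing $\mathfrak p$, exactly the $\iota_i$ with $i$ even occur in $\operatorname{Lie}B$.

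A *unitary scheme* is an abelian scheme $A$ up to prime-to-$p$ isogeny, with an $\mathcal O_{L,(p)}$-action and a prime-to-$p$ polarization inducing complex conjugation. We require $(\operatorname{Lie}A)_\iota=0$ if $\iota$ induces $\mathfrak p$ but not $w$. Its *rank* is $\dim A/[F:\mathbb Q]$. Its *support* is the set of $i$ with
$$\operatorname{rk}(\operatorname{Lie}A)_{\iota_i}\ne\operatorname{rk}(A)\cdot\operatorname{rk}(\operatorname{Lie}B)_{\iota_i}.$$

For finite $x\ne v$, put
$$H_x(A)=\underline{\operatorname{Hom}}_{\mathcal O_L}(B[x^\infty],A[x^\infty])\otimes\mathbb Q.$$
This is a lisse sheaf even if $x\mid p$, since the two factors above $x$ are then étale and multiplicative. Let $H^v(A)$ be the restricted product.

Over a reduced $k_0$-algebra $R$, let $D_i(A)$ be the $\iota_i$-part of the covariant Dieudonné crystal evaluated on $W(R)$, with Frobenius $\mathsf F$. Put
$$H_w(A)=\operatorname{Hom}(D_0(B),D_0(A))[1/p].$$
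Define $H_{\bar w}$ using $\bar\iota_0$, and put $H_v=H_w\oplus H_{\bar w}$. It carries the $\sigma$-linear operator $\Phi$ induced by $\mathsf F^r$.

The polarizations give hermitian forms $h$ on all the *realizations* $H_x$.

**Proposition 4.1.** *Unitary schemes $A_1,A_2$ with disjoint supports have a product $A_1\otimes A_2$, supported on the union, with isometries*
$$H_x(A_1\otimes A_2)\cong H_x(A_1)\otimes H_x(A_2).$$
*These are adelic away from $v$, and at $v$ they come from an isogeny of Frobenius crystals. The product commutes with base change and is functorial for isomorphisms. It is associative, commutative and distributive over direct sums, with unit $B$, compatibly with these isometries.*

*Proof.* Over $\mathbb C$, put $H(A)=\operatorname{Hom}_{\mathcal O_L}(H_1B,H_1A)$, with $\mathbb Z_{(p)}$-coefficients. This is a self-dual hermitian module and a polarized Hodge structure of weight zero. It has type $(0,0)$ outside the support and its conjugate. So
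$$H_1(B)\otimes_{\mathcal O_L} H(A_1)\otimes_{\mathcal O_L} H(A_2)$$
is polarized of type $\{(-1,0),(0,-1)\}$. This defines the product over $\mathbb C$.

The moduli problem of unitary schemes is smooth over $W(k_0)$, so every point lifts to characteristic zero and determines a hermitian space. Pairs $(A_1,A_2)$ with given hermitian spaces and full prime-to-$p$ level form the fibre over $B$ of the integral model of a PEL Shimura variety [RSZ, §§3–4]. Its group is $T_L\times U_1\times U_2$, where $T_L$ is the similitude torus of $B$ and the $U_j$ are unitary groups.

The complex construction is the morphism of Shimura varieties induced by the tensor product $T_L\times U_1\times U_2\to T_L\times U_{12}$. It is defined over $W(k_0)[1/p]$, and extends Hecke-equivariantly to the integral canonical models [Ki, KM]. By equivariance it descends to a functor on the groupoids of unitary schemes, with the required isometries for $x\nmid p$.

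For $x\mid p$ with $x\ne v$, the isometry of lisse sheaves extends from the generic fibre by normality.

At $v$, use that the isometry is a Hodge tensor on a Shimura variety of Hodge type. Its de Rham realization is horizontal and defined over $W(k_0)[1/p]$, so a multiple of it is a map of crystals on the special fibre. It commutes with Frobenius by the theorem of Blasius and Wintenberger; see [Ki, §§1.5, 2.2–2.3] and [KM].

The remaining compatibilities hold over $\mathbb C$, and hence on the flat integral models. ∎

**Lemma 4.2.** *Suppose the supports of $A_1$ and $A_1'$ are disjoint from that of $A_2$. For $f\in\operatorname{Hom}^0_L(A_1,A_1')$, there is an element of $\operatorname{Hom}^0_L(A_1\otimes A_2,A_1'\otimes A_2)$ whose realizations are the $H_x(f)\otimes1$.*

*Proof.* Replacing both $A_1$ and $A_1'$ by their direct sum, we may assume $f\in D=\operatorname{End}^0_L(A_1)$. We may also assume the base is connected. The elements for which the assertion holds form an $L$-subalgebra of $D$. By Proposition 4.1, it contains the automorphisms of the unitary scheme $A_1$.

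Let $y=-y^\dagger$ be an endomorphism divisible by $p$. Then $g=(1+y)(1-y)^{-1}$ is such an automorphism, and $y=(g-1)(g+1)^{-1}\in\mathbb Q[g]$. These elements $y$ span $D$ over $L$. ∎

Now let the base ring $R$ be perfect. Define lattices in $H_w(A)$ by
$$\Lambda_i=\mathsf F^{-i}\operatorname{Hom}(D_i(B),D_i(A))\qquad(0\le i\le r).$$
The module $\mathsf FD_i(B)$ equals $D_{i+1}(B)$ for even $i$ and $pD_{i+1}(B)$ for odd $i$. Therefore $\Lambda_r=\Phi^{-1}\Lambda_0$ and
$$p\Lambda_{i+1}\subset\Lambda_i\subset\Lambda_{i+1}\ \ (i\text{ even}),\qquad p\Lambda_i\subset\Lambda_{i+1}\subset\Lambda_i\ \ (i\text{ odd}),$$
with quotients projective over $R$. Call such a chain a *zigzag*. The support of $A$ is the set of $i$ with $\Lambda_i\neq\Lambda_{i+1}$.

Conversely, a zigzag in $H_w(A)$ defines a Dieudonné module, and hence a $p$-divisible group [Lau, Theorem D]. Put this group at $w$ and its dual at $\bar w$. We obtain a unitary scheme with the given zigzag and a polarized quasi-isogeny to $A$.

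Let $\Sigma_j=[2e(j-1),2ej)$ for $1\le j\le M+1$, and suppose $A$ is supported in $\Sigma_1$. Delay its zigzag by $2e(j-1)$ steps, repeating $\Lambda_0$ at the beginning. This gives $A_j$, isogenous to $A$ and supported in $\Sigma_j$. For $0\le a,b\le M$ put
$$A^{\otimes a}=A_1\otimes\dots\otimes A_a,\qquad\mathcal R_{a,b}(A)=\operatorname{Hom}^0_L(A^{\otimes a},A^{\otimes b}).$$
We regard elements of $\mathcal R_{a,b}$ as families of maps $H_x(A)^{\otimes a}\to H_x(A)^{\otimes b}$.

**Proposition 4.3.** *The spaces $\mathcal R_{a,b}$ contain the permutations. They are closed under composition, adjoints and tensor products, as long as degrees stay at most $M$. Any $L$-linear quasi-isogeny between unitary schemes supported in $\Sigma_1$ identifies their spaces $\mathcal R_{a,b}$.*

*Proof.* Composition and adjoints are clear.

Consider a product $A_{j_1}\otimes\dots\otimes A_{j_a}$ with distinct indices. By Lemma 4.2, replacing one index by an unused one is realized by a quasi-isogeny that induces the identity on each $H_x(A)^{\otimes a}$. Since $a\leq M$, there is always an unused index, so these moves connect all sequences of distinct indices. Together with commutativity, this gives the permutations.

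Applying Lemma 4.2 with second factor $A_{M+1}$, and then moving that index, shows closure under $f\mapsto f\otimes1$. Permutations and composition then give all tensor products.

The last assertion follows by applying Lemma 4.2 to one factor at a time. ∎

## 5. The moduli space

Let $K^v=\prod_{x\neq v} K_x\subset G(\mathbb A^{v,\infty})$ be compact open. Choose a $K^v$-stable $\mathcal O_L$-lattice in $V_L$ that is self-dual above $p$. Assume that $K^v$ is *small*: it acts trivially on this lattice modulo some odd prime different from $p$.

For a perfect $k_0$-algebra $R$, let $X(R)$ be the set of isomorphism classes of the following data.

1. A unitary scheme $A$ of rank $N$ supported in $\Sigma_1$, and a tuple $t\in\bigoplus\mathcal R_{0,m_i}(A)$ that is a $G$-structure on $H_v(A)$. Let $\mathcal T$ be the resulting $G$-torsor over $W(R)[1/p]$. The operator $\Phi$ acts on it.
2. A $K^v$-level structure $\eta:(V_L,h_0,t_0)\otimes\mathbb A^{v,\infty}\cong(H^v(A),h,t)$, matching the integral lattices at the places above $p$ other than $v$.
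3. Two extensions $\mathcal E,\mathcal E'$ of $\mathcal T$ to $\mathcal I$-torsors over $W(R)$, such that
$$\mathcal E\mathcal P=\mathcal E'\mathcal P,\qquad\Phi(\mathcal E')\mathcal K=\mathcal E\mathcal K.$$

We require the lattices $\Lambda_0,\dots,\Lambda_{2e}$ of $A$ to be
$$\mathcal E(V_0),\dots,\mathcal E(V_e)=\mathcal E'(V_e),\ \mathcal E'(V_{e-1}),\dots,\mathcal E'(V_0).\tag{5.1}$$
For any pair as in (3), the chain (5.1), continued constantly, is a zigzag supported in $\Sigma_1$.

**Proposition 5.1.** *$X$ is the perfection of a projective $k_0$-scheme.*

*Proof.* Let $S$ be the quasi-projective PEL moduli scheme of unitary schemes with the signature prescribed by (5.1) and principal level at the chosen odd prime.

The Lie algebra has zero $\iota_{r-1}$-component. On the other hand, the Lie algebra of a nonzero torus with $\mathcal O_{L,(p)}$-action has a nonzero component at every embedding. So semistable reduction is good reduction, and $S$ is projective.

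The abelian schemes $A^{\otimes m_i}$ exist over $S^{\rm perf}$ and descend to a model of finite type. Conditions (2) and (5.1) bound the denominators of $t$ uniformly, and they fix each $t_i^\dagger t_i$. Homomorphisms with these bounds form a finite scheme over $S^{\rm perf}$: it is of finite type by the theory of Hilbert schemes, unramified by rigidity, and proper by the Néron property.

Over each connected component of this scheme, the choices of $\eta$ lifting the principal level form a finite étale cover, possibly empty. The condition in (1) is closed by Lemma 3.1.

The torsor $\mathcal T$ gives a section of $\operatorname{Isom}(V_0,\Lambda_0)/\mathcal K$ over $W(R)[1/p]$. This quotient is affine because $\mathcal K$ is reductive. Integrality of an element of $W(R)[1/p]$ is a closed condition on $\operatorname{Spec}R$. So the section extends over $W(R)$ on a closed locus, where it defines $\mathcal E\mathcal K$.

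The choices of $\mathcal E$ now form a perfected flag bundle, and the choices of $\mathcal E'$ form a perfected $\mathbb P^1$-bundle over it. The remaining conditions are equalities of lattices, which are closed. ∎

**Proposition 5.2.** *Let $X_0$ be a reduced projective model of $X_k$. At every closed point $y$, the perfection of $\widehat{\mathcal O}_{X_0,y}$ is isomorphic to the perfection of $k[[z_1,\dots,z_d]]$.*

*Proof.* Let $R$ be a reduced complete noetherian local $k$-algebra with residue field $k$. Put
$$R_n=R^{1/p^n},\qquad R_\infty=\bigcup R_n,\qquad\mathbb W=\bigcup W(R_n).$$
The ring $\mathbb W$ is $p$-torsion-free and $p$-henselian, with completion $W(R_\infty)$. We will identify lifts of $y$ to $X(R_\infty)$, naturally in $R_\infty$, with $d$-tuples in the maximal ideal of $R_\infty$. Yoneda's lemma then gives the result.

Sections $\epsilon,\epsilon'$ of $\mathcal E,\mathcal E'$ determine $(g_1,g_2)\in\mathcal K\times\mathcal P$ by
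$$\Phi\epsilon'=\epsilon g_1,\qquad\Phi\epsilon=(\Phi\epsilon')g_2.$$
Changing the sections acts by
$$(g_1,g_2)\mapsto\big(i_1g_1i_2^{-1},\ i_2g_2\sigma(i_1)^{-1}\big),\qquad i_1,i_2\in\mathcal I.\tag{5.2}$$
Fix sections at $y$, giving a pair $(\bar g_1,\bar g_2)$ over $W(k)$.

*Step 1. Lifts of $y$ correspond to lifts of $(\bar g_1,\bar g_2)$ to $\mathbb W$, modulo (5.2) with $i_1,i_2\in\mathcal I(\mathbb W)$ lifting $1$.*

The abelian schemes and homomorphisms attached to a lift are defined over some $R_n$. Their crystals descend $(\mathcal T,\Phi)$ to $\mathbb W[1/p]$. The sections of $\mathcal E$ and $\mathcal E'$ form nonempty open subsets of $\mathcal T(W(R_\infty)[1/p])$. Since $\mathcal T$ is smooth and affine, $\mathcal T(\mathbb W[1/p])$ is dense there [GR, 5.4.21]. So we can choose the sections over $\mathbb W[1/p]$, and adjust them by $\mathcal I(W(k))$ to lift the fixed ones. This gives a well-defined class of pairs over $\mathbb W$.

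Conversely, given a pair, put $\Phi=g_1g_2\sigma$, $\epsilon=1$ and $\epsilon'=\sigma^{-1}(g_2)^{-1}$. The zigzag (5.1) defines a graded Dieudonné module over $\mathbb W$. Its structure matrix in a normal decomposition lies in some $W(R_n)$, so it defines a display over $R_n$. This display is nilpotent, since Verschiebung is divisible by $p$ at an unused even grade.

Nilpotent displays are equivalent to infinitesimal $p$-divisible groups, compatibly with Dieudonné crystals [Lau, Theorem C and Proposition 2.1]. So we get a deformation of $A_y[w^\infty]$. Use its dual at $\bar w$; the other factors above $p$ deform uniquely. Serre–Tate theory and the polarization give a unitary scheme $A$ over $R_n$.

There are unused grades of both parities, so $B[v^\infty]$ and $A^{\otimes m_i}[v^\infty]$ are infinitesimal. After increasing $n$, full faithfulness turns the $\Phi$-invariant tensor $t_0$ into quasi-homomorphisms between them. By Serre–Tate theory, $t$ lifts. The level structure lifts uniquely.

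Full faithfulness and Serre–Tate theory also show that the two constructions are inverse.

*Step 2. A normal form.*

Choose $\mathcal O$-morphisms $\psi_1:\mathbb A^{d-1}\to\mathcal K$ and $\psi_2:\mathbb A^1\to\mathcal P$ from affine spaces, sending $0$ to $1$, that reduce to charts on $\mathcal I\backslash\mathcal K$ and $\mathcal I\backslash\mathcal P$. We claim that each class contains exactly one pair
$$\big(\psi_1([z'])\bar g_1,\ \psi_2([z''])\bar g_2\big),\tag{5.3}$$
where $(z',z'')$ has coordinates in the maximal ideal and brackets denote Teichmüller lifts.

Let $(g_1,g_2)$ be defined over $W(R')$, where $R'=R_n$. First omit the factor $\sigma(i_1)^{-1}$ from (5.2). The second coordinate then determines $z''$ and $i_2$ uniquely. The first coordinate then determines $z'$ and $i_1=:\Psi(g_1,g_2)$.

The scheme $\mathcal I$ is a dilatation of both $\mathcal P$ and $\mathcal K$. So each of these two steps divides by $p$ certain Witt vectors whose zeroth coordinate vanishes. If such a vector lies in $W(\mathfrak a)$ for an ideal $\mathfrak a\subset R'$, the quotient lies in $W(\mathfrak a^{1/p})$. Hence $\Psi$ takes values in $\mathcal I(W(R'^{1/p^2}))$, and it carries congruences modulo $W(\mathfrak a)$ to congruences modulo $W(\mathfrak a^{1/p^2})$.

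The actual problem is the fixed point equation
$$i_1=\Psi\big(g_1,g_2\sigma(i_1)^{-1}\big).$$
Since $r\ge3$, the map $\sigma$ sends $W(R'^{1/p^2})$ into $W(R')$, and $W(\mathfrak a^{1/p^2})$ into $W(\mathfrak a^2)$. The right side is therefore a contraction on the complete set of lifts of $1$ in $\mathcal I(W(R'^{1/p^2}))$. It has a unique fixed point for every large $n$, which proves the claim. ∎

**Corollary 5.3.** *Let $\ell\ne p$, and let $\mathcal L$ be a lisse $\bar{\mathbb Q}_\ell$-sheaf on $X$ that is pointwise pure of weight zero. Then $H^i(X_k,\mathcal L)$ is pure of weight $i$.*

*Proof.* Local cohomology is unchanged by perfection, and by completion (regular base change). So at each closed point it is one-dimensional and concentrated in degree $2d$. Thus $X_0$ is a rational homology manifold and satisfies Poincaré duality. The weight bound of [De, §3.3], applied to $\mathcal L$ and its dual, gives purity. ∎

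## 6. Counting points

Fix a small level $K^{u,v}$ away from $u,v,\infty$ at which $\pi$ has a nonzero fixed vector. From now on, $X$ is the disjoint union of the spaces of §5 with levels $K_jK^{u,v}$.

Fix $\bar{\mathbb Q}_\ell\cong\mathbb C$. Let $\mathcal L$ be the sheaf attached, on the $j$-th space, to $\rho_j^\vee\otimes\xi^\vee$ and the torsor of level structures. Put
$$f^v=f_u\otimes\frac{1_{K^{u,v}}}{\operatorname{vol}K^{u,v}}\otimes\frac{\operatorname{tr}\xi^\vee}{\operatorname{vol}G(F\otimes\mathbb R)}.$$

Let $n$ be a multiple of $n_0$. Put $Q=q^n$, $\mathcal O_n=W(\mathbb F_Q)$ and $F_n=\mathcal O_n[1/p]$. Give $\mathcal K(\mathcal O_n)$ volume one, and define a spherical function on $G(F_n)$ by
$$\phi_n(g)=\#\Big\{(g_1,g_2)\in\mathcal K(\mathcal O_n)\times^{\mathcal I(\mathcal O_n)}\mathcal P(\mathcal O_n)/\mathcal I(\mathcal O_n)\ :\ gg_1g_2\in\mathcal K(\mathcal O_n)\Big\}.$$

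**Proposition 6.1.** *The sheaf $\mathcal L$ is pointwise pure of weight zero, and*
$$\sum_{y\in X(\mathbb F_Q)}\operatorname{tr}(\mathrm{Fr}_y\mid\mathcal L)=\sum_{c\in\mathfrak c(F)}\kappa(c)\,SO_c(\phi_n)\prod_{x\ne v}SO_c(f_x).$$

*Proof.* *Step 1. One isogeny class.*

Let $A/\mathbb F_Q$ be a unitary scheme of rank $N$ supported in $\Sigma_1$. Put
$$\gamma=\mathrm{Fr}_B\mathrm{Fr}_A^{-1}\in\operatorname{End}^0_L(A).$$
This element is semisimple, with eigenvalues of weight zero. It acts on $H_x$ as geometric Frobenius for $x\ne v$, and on $H_v$ as $\Phi^n$. In particular $\mathcal L$ is pure of weight zero.

Tate's theorem on homomorphisms of abelian varieties gives
$$\mathcal R_{a,b}\otimes_FF_x=\begin{cases}\operatorname{Hom}_\gamma(H_x^{\otimes a},H_x^{\otimes b}),&x\neq v,\\ \operatorname{Hom}_\Phi(H_v^{\otimes a},H_v^{\otimes b}),&x=v.\end{cases}\tag{6.1}$$

By Proposition 4.3, the formulas of Lemma 3.1 can be evaluated inside $\mathcal R$. So a tuple $t\in\bigoplus\mathcal R_{0,m_i}$ that is a $G$-structure in one realization is a $G$-structure in all of them. In that case $\gamma$ has the same class $c\in\mathfrak c(F)$ in every realization.

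Since $H^1$ of $G$ vanishes over $p$-adic fields, each realization of $(A,t)$ can be trivialized. At almost all places this can be done integrally, by spreading out $U(V_L)/G$ and applying Lang's theorem. We obtain $(\gamma_x)\in G(\mathbb A^{v,\infty})$, and $\Phi=\delta\sigma$ with $\delta\in G(F_n)$.

Let $I$ be the group of self-quasi-isogenies preserving the $L$-action, the polarization and $t$. By (6.1), its localizations are the centralizers of the $\gamma_x$ and the twisted centralizer of $\delta$. The trace form on $\operatorname{Lie}I$ is $F$-rational, and is a fixed rational multiple of the Killing form. So the measure conventions of §2 apply.

A choice of $\eta$ and $(\mathcal E,\mathcal E')$ determines a unique member of the isogeny class satisfying the lattice conditions of §5. The number of pairs $(\mathcal E,\mathcal E')$ with $\mathcal E\mathcal K=g\mathcal K$ is $\phi_n(g^{-1}\delta\sigma(g))$. Counting modulo $I(F)$, as in [K3, §16], shows that the isogeny class of $(A,t)$ contributes
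$$\kappa(c)\,\tau(I)\,\frac{\operatorname{tr}\xi^\vee(c)}{\operatorname{vol}I(F\otimes\mathbb R)}\;TO_\delta(\phi_n)\prod_{x\ne v,\ x\nmid\infty}O_{\gamma_x}(f_x).\tag{6.2}$$

*Step 2. Existence of an abelian variety.*

Fix $c$, and let $P\in F[T]$ be its characteristic polynomial on $V$. Suppose the $c$-term on the right side of the proposition is nonzero. We show that some $A$ as in Step 1 has $\gamma$ with characteristic polynomial $P$.

The roots $\alpha$ of $P$ have all archimedean absolute values equal to one, and are units away from $v$. Moreover, some $\delta$ with $\phi_n(\delta)\ne0$ has semisimple norm of class $c$. Such a $\delta$ moves $V_0$ between $p^{e/2}V_0$ and $p^{-e/2}V_0$. So above $v$ we have $|\operatorname{ord}\alpha|\le ne/2$, where $\operatorname{ord}p=1$. Since $\mathrm{Fr}_B$ has valuation $nr/2$ at $w$ and $\bar w$, each $\mathrm{Fr}_B\alpha^{-1}$ is an integral Weil $Q$-number of weight one.

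By Honda–Tate theory with $L$-action [K3, §§3, 10], the required abelian variety exists provided that
$$m_\alpha\,[L(\alpha)_y:\mathbb Q_p]\,\frac{\operatorname{ord}_y(\mathrm{Fr}_B\alpha^{-1})}{\operatorname{ord}_yQ}\in\mathbb Z$$
for all $y\mid p$, where $m_\alpha$ is the multiplicity of $\alpha$ in $P$.

The contribution of $\mathrm{Fr}_B$ is integral because $B$ exists. The contribution of $\alpha$ vanishes unless $y\mid v$. In that case it is
$$-\tfrac1n\operatorname{ord}\det\big((\delta\sigma)^n\mid V_y\big),$$
where $V_y\subset V\otimes F_n$ is the primary component for the corresponding factor of $P$ over $F_v$. This is an integer, because $V_y$ is stable under $\delta\sigma$.

Choose a polarization inducing conjugation on $L$ [K3, §9]. After an isogeny, $\mathcal O_L$ acts, and a further modification above $\bar{\mathfrak p}$ makes the polarization prime to $p$. The result is a unitary scheme $A$.

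A semilinear operator over $F_n$ is determined by the conjugacy class of its $n$-th power, so $(H_w(A),\Phi)\cong(V\otimes F_n,\delta\sigma)$. This space contains a zigzag (5.1). We may therefore take $A$ supported in $\Sigma_1$.

Thus, if no such $A$ exists, the $c$-terms on both sides vanish. Otherwise, fix one.

*Step 3. A homogeneous space.*

Let $J$ be the unit group of the semisimple algebra $\mathcal R_{1,1}$, viewed over $F$. Its $H^1$ vanishes over every field.

Consider pairs $(\beta,t)$ with $\beta=\beta^\dagger\in J$ and $t\in\bigoplus\mathcal R_{0,m_i}$. Let $Z$ be the reduced $F$-variety of pairs for which the formulas of Lemma 3.1 say that $t$ is a $G$-structure for $h(\beta\,\cdot,\cdot)$ and that $\gamma$ has class $c$. These formulas make sense in $\mathcal R$, since the new adjoint of $t_i$ is $t_i^\dagger\beta^{\otimes m_i}$.

By (6.1), over $\bar F_x$ the variety $Z$ parametrizes the $\gamma$-invariant hermitian forms and $G$-structures on $H_x$ for which $\gamma$ has class $c$. It is nonempty because $\gamma$ has characteristic polynomial $P$. Semisimple elements of the same class are geometrically conjugate. So $Z$ is homogeneous under $J$, and its stabilizers are centralizers in $G$.

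Again by (6.1), for finite $x\ne v$ the $J(F_x)$-orbits on $Z(F_x)$ are the semisimple conjugacy classes of class $c$ in $G(F_x)$. At $v$ they are the $\sigma$-conjugacy classes in $G(F_n)$ whose norm is semisimple of class $c$.

By Tate's theorem and Proposition 4.3, the polarized isogeny classes of pairs $(A',t')$ of class $c$ are the $J(F)$-orbits on $Z(F)$ with $\beta$ totally positive. Here, as in Step 2, a polarization can be made prime to $p$ without changing the zigzag.

*Step 4. The real places.*

Let $x$ be a real place, and identify $L\otimes_FF_x$ with $\mathbb C$. We claim that there is a positive definite hermitian space $H$ with an action of $\gamma$ such that
$$\mathcal R_{a,b}\otimes_L\mathbb C=\operatorname{Hom}_\gamma(H^{\otimes a},H^{\otimes b})\qquad(a,b\le M_0),\tag{6.3}$$
compatibly with all operations, including adjoints.

Extend $L\to\mathbb C$ to an abstract embedding of an $\ell$-adic completion of $L$. By (6.1), this gives a complex space $H$ for which (6.3) holds up to degree $M$. It remains to find a hermitian form inducing the antilinear extension of $\dagger$.

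Positivity of the Rosati involution gives $\operatorname{tr}(f^\dagger f)>0$ for $f\ne0$. In particular, we can choose an eigenbasis $e_1,\dots,e_N$ for $\gamma$ whose coordinate projections are fixed by $\dagger$.

Let $\mathbf i,\mathbf j$ be multi-indices of length at most $M$ such that $e_{\mathbf i}$ and $e_{\mathbf j}$ have the same $\gamma$-eigenvalue. The matrix unit $E_{\mathbf{ij}}:e_{\mathbf j}\mapsto e_{\mathbf i}$ equals $E_{\mathbf{ii}}E_{\mathbf{ij}}E_{\mathbf{jj}}$. Hence
$$E_{\mathbf{ij}}^\dagger=C_{\mathbf{ij}}E_{\mathbf{ji}},\qquad C_{\mathbf{ij}}>0.$$
These constants are multiplicative under concatenation and satisfy $C_{\mathbf{ji}}=C_{\mathbf{ij}}^{-1}$. They equal $1$ if $\mathbf i$ is a permutation of $\mathbf j$.

Let $\chi_{\mathbf i}\in\mathbb Z^N$ count the entries of $\mathbf i$. For lengths at most $M_0$, it follows that $\log C_{\mathbf{ij}}$ depends only on $\chi_{\mathbf i}-\chi_{\mathbf j}$. By the choice of $M$, this function respects every linear relation among these differences. So it is the restriction of a linear form $(l_1,\dots,l_N)$ on $\mathbb R^N$.

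Declare the $e_i$ orthogonal, with $\|e_i\|^2=\exp l_i$. The adjoint of $E_{\mathbf{ij}}$ for this form is $C_{\mathbf{ij}}E_{\mathbf{ji}}$. This proves the claim.

Invariant polynomials separate the orbits of a compact group. So every positive definite $G$-structure over $F_x$ is isomorphic to the standard one. By (6.3), the orbits in $Z(F_x)$ with $\beta$ positive therefore correspond to the conjugacy classes of class $c$ in $G(F_x)$, with the same stabilizers.

*Step 5. Summation.*

Apply Lemma 2.2 to $Z$. At finite places, let $\omega_x$ be the Kottwitz sign times the orbital or twisted orbital integral. At real places, use the same definition on positive orbits and zero on the others. Lemma 2.1 gives the hypothesis at $u$. The hypothesis at almost all places follows from Step 1 and [K1, §7].

The sum of (6.2) over isogeny classes of class $c$ is then the $c$-term of the proposition. ∎

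## 7. Purity under hypothesis (R)

Combine Proposition 6.1 with (2.1), (2.2) and the Grothendieck–Lefschetz formula. For every positive multiple $n$ of $n_0$ we get
$$\sum_i(-1)^i\operatorname{tr}\big(\mathrm{Fr}_{q^n}\mid H^i(X_k,\mathcal L)\big)=\sum_{\pi'}a(\pi')\,\hat\phi_n\big(s(\pi'_v)^n\big).\tag{7.1}$$
Here $\hat\phi_n$ is the Satake transform. The sum runs over finitely many automorphic representations unramified at $v$. The coefficients
$$a(\pi')=\operatorname{mult}(\pi')\operatorname{tr}\pi'^v(f^v)$$
are nonnegative and independent of $n$, and $a(\pi)>0$.

Let $\mu$ be the coroot of the highest root, $W$ the Weyl group, and $\varrho$ the half-sum of positive roots. Write $K=\mathcal K(\mathcal O_n)$.

The function $\phi_n$ is supported on $K\sqcup K\mu(p)K$. Its value on $K$ is the number of $\mathbb F_Q$-points of the flag variety. Since $|K\mu(p)K/K|=Q\,|(G/P_\mu)(\mathbb F_Q)|$, its value on the other double coset is $P_1(Q)$, where $P_1$ is the Poincaré polynomial of the stabilizer of $\mu$ in $W$.

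The only dominant coweight strictly below $\mu$ is zero. Hence
$$\hat\phi_n(s)=P_1(Q)\,Q^{\langle\varrho,\mu\rangle}\sum_{\lambda\in W\mu}\lambda(s)+P_0(Q).$$
Evaluating at the trivial representation shows that $P_0$ is an integer polynomial independent of $n$. The polynomial $P_1$ has nonnegative coefficients and constant term $1$.

Both sides of (7.1) are finite linear combinations of the linearly independent functions $n\mapsto z^{n/n_0}$. Fix $\lambda\in W\mu$ and put
$$z=\big(q^{\langle\varrho,\mu\rangle}\lambda(s(\pi_v))\big)^{n_0}.$$
Either $z$ is an integral power of $q^{n_0}$, or it has a positive coefficient on the right side. In the second case it is a Frobenius eigenvalue on some $H^i$ with $i$ even. By Corollary 5.3, in both cases $\lambda(s(\pi_v))$ is an even Weil $q$-number.

The orbit $W\mu$ generates the coroot lattice. This proves Theorem A(1) for definite $G$ under (R).

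## 8. Proof of Theorem A

### Reduction to a definite group

Let $f_\infty$ be the average of the pseudo-coefficients of the discrete series with the infinitesimal character of $\xi$, multiplied by $(-1)^{q(G)}$. Here $2q(G)$ is the dimension of the symmetric space. The stable orbital integrals of $f_\infty$ equal those of the normalized function $\operatorname{tr}\xi^\vee$ on $G^c(F\otimes\mathbb R)$ [K4, Lemma 3.1].

Take $f_u$ as before, and let $f_v$ be any spherical function. At the other finite places, take characteristic functions of compact open subgroups fixing a vector of $\pi$.

This test function is supercuspidal at $u$ and cuspidal at infinity. Its orbital integrals at infinity vanish off the elliptic semisimple set [Ar2, Theorem 5.1]. By Arthur's simple trace formula [Ar1, §7], its cuspidal trace is the sum of the elliptic terms. By Lemma 2.2 this sum is $T(f)$. By (2.2) it equals the corresponding trace for $G^c$.

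Because of the regularity in (∞), only discrete series contribute at infinity [VZ]. So all coefficients on the side of $G$ have the same sign. By linear independence of characters of the spherical Hecke algebra at $v$, there is an automorphic representation $\pi^c$ of $G^c$ with
$$s(\pi^c_v)=s(\pi_v),\qquad\operatorname{tr}\pi^c_u(f_u)\ne0.$$
It satisfies (S). We may therefore assume that $G$ is definite.

### Creating unused grades

The following is a simple case of Labesse's base change argument [La2].

Choose $V,t_0,M$ over $F$. Choose $\mathcal I,\mathcal P,V',e$ over the unramified sextic extension of $F_v$, which splits $G$. Let $l\equiv6\pmod{12}$ with $l\ge2e(M+2)$.

Since $4\nmid l$, the Grunwald–Wang theorem gives a cyclic extension $F'/F$ of degree $l$ in which $v$ is inert, while $u$, the real places, and the other places above $p$ split completely. Then $F'$ is totally real and unramified at $p$. Hypothesis (R) holds at the place $v'$ above $v$, with the same $e$ and $M$.

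Let $\theta$ generate $\mathrm{Gal}(F'/F)$. We choose $f$ on $G(\mathbb A)$ and $\phi$ on $G(\mathbb A_{F'})$ with $SO_c(f_x)=SO_c(\phi_x)$ everywhere, as follows.

* At $u$ and at infinity, take the functions of §6. These places split, so it suffices to write $f_x$ as a convolution of $l$ functions. Take $f_x$ as the first factor and suitable idempotents as the others.
* At $v$, let $\phi_v$ be any spherical function, and put $f_v=b\phi_v$.
* At other places where $G$, $\pi$ and $F'$ are unramified, use unit elements and (2.1).
* At the remaining places, take $f_x=1_{K_x}$ with $K_x$ very small.

In the last case a matching $\phi_x$ exists by descent at the identity [La2, §3.1]. Indeed, let $\Omega\subset G(F_x)$ be a small invariant neighbourhood of $1$. The map $(g,y)\mapsto g^{-1}y\theta(g)$ embeds $G(F'\otimes F_x)\times^{G(F_x)}\Omega$ as an open set. On $\Omega$ the norm is $y\mapsto y^l$, an open embedding that preserves centralizers.

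Apply Lemma 2.2, with $J=\operatorname{Res}_{F'/F}G$, to the twisted trace formula for the compact quotient $G(F')\backslash G(\mathbb A_{F'})$. With $R$ denoting the regular representations, this gives
$$\operatorname{tr}\big(R(\phi)\theta\big)=T(f)=\operatorname{tr}R(f).$$

As functions of $\phi_v$, both sides are finite combinations of characters of the spherical Hecke algebra. On the right, all coefficients are nonnegative, and the character with parameter $s(\pi_v)^l$ has a positive coefficient.

So there is an automorphic representation $\Pi$ of $G(\mathbb A_{F'})$ with $s(\Pi_{v'})=s(\pi_v)^l$ on which $\phi^v$ acts nontrivially. At one place above $u$ it contains some $\rho_j$, so it satisfies (S).

By §7, the eigenvalues of $\mathrm{Ad}\,s(\pi_v)^l$ are even Weil $q_v^l$-numbers. This proves part (1).

### Temperedness

Write $\pi_v$ as the Langlands quotient of $I(1)$, where
$$I(y)=\operatorname{Ind}_P^G(\pi_0\otimes\chi_{y\nu}).$$
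Here $\pi_0$ is a summand of a unitary unramified principal series of the Levi factor, and $\nu$ is real and strictly dominant for $P$.

Suppose $\nu\ne0$. By part (1), $\langle\nu,\alpha^\vee\rangle$ is a positive integer for every absolute root $\alpha$ in the unipotent radical of $P$.

If $\pi_v$ is generic, then $I(1)$ is irreducible by the standard module theorem [HM, HO].

For $y>1$, factor the long intertwining operator into rank one operators on unramified principal series. Each has $\langle y\nu,\alpha^\vee\rangle>1$. Unramified principal series of $SL_2$ and $SU_3$ are irreducible in this range, which lies beyond the parameter of the trivial representation. So every factor is bijective, and $I(y)$ is irreducible for all $y\ge1$.

Since $\pi_v$ is unitary, some Weyl element sends $(P,\pi_0,\nu)$ to $(\bar P,\pi_0,-\nu)$. The corresponding intertwining operators, normalized on the spherical vector, give a continuous family of nondegenerate invariant hermitian forms on the $I(y)$. The form is positive at $y=1$, and hence for all $y\ge1$.

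But Satake parameters of unitary representations are bounded. This contradiction shows that $\nu=0$, so $\pi_v$ is tempered. ∎

Corollary B follows, since the local components of a globally generic representation are generic.
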